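\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\M{\mathcal{M}}
\newcommand\U{\mathcal{U}}
\newcommand\W{\mathcal{W}}
\newcommand\E{\mathcal{E}}
\newcommand\T{\mathcal{T}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\tr{\operatorname{tr}}
\newcommand\bt{b_1^{(2)}}

\title[Characteristic quotients of free groups]{The first $\ell^2$--Betti number of characteristic quotients of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every proper characteristic quotient of a free group $F_n$ of rank $n\geq 3$ has vanishing first $\ell^2$--Betti number. More generally, $\bt(F_n/K)=0$ for every nontrivial normal subgroup $K$ whose orbit under $\Aut(F_n)$ is finite. The bound on the rank is sharp. The proof combines affiliated operators with a maximum principle for a Fuglede--Kadison determinant over a family of punctured spheres.
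\end{abstract}
\maketitle

\section{Introduction}

Let $F_n$ be the free group of rank $n$, and let $Q$ be a quotient of $F_n$. The \emph{first $\ell^2$--Betti number} $\bt(Q)$ is the von Neumann dimension of the reduced cohomology $\overline{H}^1(Q,\ell^2Q)$. It equals $n-1$ for the free group itself, and it is positive exactly when a Cayley graph of $Q$ carries a nonconstant harmonic function of finite energy~\cite{BV,PT}. We are concerned with the following problem: can $\bt$ remain positive when relations are imposed on $F_n$ in a way which does not depend on a choice of basis?

Positivity can survive a great many relations. For instance, L\"uck and Osin~\cite{LO} construct finitely generated torsion groups with $\bt>0$. If the relations form a characteristic subgroup, however, then each relator brings along its whole orbit under $\Aut(F_n)$, and the usual lower bounds give nothing.

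The best known characteristic quotients are the free Burnside groups. For these, Feldkamp and Kionke~\cite{FKi} proved that $\bt$ vanishes when the exponent is a large prime. There are many characteristic quotients which are not defined by a law. Examples include the quotients by the $k^{th}$ powers of all primitive elements~\cite{BH}, and the infinite simple characteristic quotients of Coulon and Fournier-Facio~\cite{CFF}. We know of no earlier treatment of the problem in this generality.

\subsection{Main results}

We solve the problem in every rank. It is enough to ask that the relations be invariant under a finite index subgroup of $\Aut(F_n)$.

\begin{thm}\label{thm:main}
Let $n\geq 3$, and let $K$ be a nontrivial normal subgroup of $F_n$ whose orbit under $\Aut(F_n)$ is finite. Then $\bt(F_n/K)=0$.
\end{thm}

\begin{cor}\label{cor:char}
For $n\geq 3$, every proper characteristic quotient of $F_n$ has vanishing first $\ell^2$--Betti number.
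\end{cor}

Thus a single nontrivial word, together with its images under automorphisms, always lowers $\bt$ from $n-1$ to $0$. Corollary~\ref{cor:char} applies in rank at least three to all the examples above, with no condition on the exponent. Groups with infinitely many ends and groups of deficiency at least two have $\bt>0$ (see~\cite{BV,Luck}), so we also obtain the following.

\begin{cor}
Under the hypotheses of Theorem~\ref{thm:main}, the group $F_n/K$ has at most two ends and has no presentation of deficiency two or more. Every harmonic function of finite energy on its Cayley graph is constant.
\end{cor}

The hypothesis on the rank cannot be removed. Every automorphism of $F_2=\langle x,y\rangle$ sends $[x,y]$ to a conjugate of $[x,y]^{\pm1}$. Hence for $k\geq 2$, the Fuchsian group $\langle x,y\mid [x,y]^k\rangle$ is a characteristic quotient of $F_2$, and its first $\ell^2$--Betti number is $1-1/k$.

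\subsection{Structure of the paper}

We argue by contradiction. In Section~\ref{sec:factors}, we use transvections to show that every cocycle is a limit of coboundaries on each proper free factor. This settles the case in which some primitive element has infinite order in the quotient. In Section~\ref{sec:energy}, we treat the remaining case by viewing $F_n$ as the fundamental group of a punctured sphere and moving one puncture.

\subsection{Remarks on motivation}

Theorem~\ref{thm:main} belongs with the questions around Wiegold's conjecture~\cite{Lub}, which predict that $\Aut(F_n)$ has few small orbits on the quotients of $F_n$ once $n\geq3$. Formanek and Procesi~\cite{FP} showed that in a linear representation of $\Aut(F_n)$, the inner automorphisms coming from a proper free factor have virtually solvable image. Hanany recently proved that over $\mathbb{C}$ the whole group of inner automorphisms has virtually unipotent image~\cite{Han1}, and that homomorphisms from finite index subgroups of $\Aut(F_n)$ to $\Z$ vanish on inner automorphisms~\cite{Han2}.

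The plan of treating free factors first and then passing to a punctured sphere is the one followed by Hanany. Its first step goes back to~\cite{FP}, and its second to the theorem of Boggi--Putman--Salter~\cite{BPS} on the homology of finite covers of surfaces. Those results concern finite dimensional coefficients, and do not apply to $\ell^2Q$. We take the use of affiliated operators from Peterson--Thom~\cite{PT}. The analysis in Section~\ref{sec:energy} adapts Ahlfors' construction of holomorphic differentials on nearby surfaces~\cite{Ahl}, and the subharmonicity of the logarithmic Hodge volume of an isotropic subspace, as used by Kontsevich and Forni (see~\cite{Forni}).

\section{Cocycles on free factors}\label{sec:factors}

For the rest of the paper, we suppose that $K$ is a counterexample to Theorem~\ref{thm:main}. We write $F=F_n$ and $Q=F/K$, and we let $\Gamma<\Aut(F)$ be the stabilizer of $K$, which has finite index. We use the same letter for an element of $F$ and its image in $Q$. We set
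\[L=\overline{H}^1(Q,\ell^2Q),\qquad d=\dim_Q L=\bt(Q)>0.\]
Here cocycles satisfy $b(gh)=b(g)+gb(h)$, the space of cocycles is normed by the values on a fixed basis of $F$, and $L$ is a Hilbert module for right translation by $Q$. Since $d>0$, the group $Q$ is not virtually cyclic.

\subsection{Affiliated operators}

Let $\M$ be the von Neumann algebra of $Q$, with trace $\tau$, and let $\U$ be the $*$--algebra of operators affiliated with $\M$. We have
\[\Z Q\subset\M\subset\ell^2Q\subset\U.\]
For $x\in\U$, let $s(x)$ be the smallest projection with $x\,s(x)=x$, and let $\lambda_r(x)$ be the trace of the spectral projection of $|x|$ for $(r,\infty)$. Then $\lambda_r(x)\to0$ as $r\to\infty$. Automorphisms of $Q$ extend to $\U$ and preserve each $\lambda_r$. We will use the following standard facts (see~\cite{FaK} and Chapter 8 of~\cite{Luck}).

\begin{itemize}
\item[(U1)] Let $\Delta=\sum_{j=1}^m x_j^*x_j$. Then $s(\Delta)=\bigvee_j s(x_j)$, and there is a $y\in\U$ with $y\Delta=\Delta y=s(\Delta)$. In particular, $\bigvee_j s(x_j)$ lies in the left ideal generated by the $x_j$.
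\item[(U2)] Given $x_1,\ldots,x_m\in\U$ and $\epsilon>0$, there is a projection $e$ with $\tau(e)>1-\epsilon$ such that $x_je\in\M$ for all $j$.
\item[(U3)] Both $\lambda_{r+r'}(x+y)$ and $\lambda_{rr'}(xy)$ are at most $\lambda_r(x)+\lambda_{r'}(y)$. If $e$ is a projection, then $\lambda_0(ex)\leq\tau(e)$.
\end{itemize}

A cocycle $b$ is \emph{weakly inner} on a subgroup $A<F$ if there is a $v\in\U$ with $b(g)=gv-v$ for all $g\in A$. It is \emph{inner} on $A$ if $v$ can be chosen in $\ell^2Q$.

\begin{lem}\label{lem:approx}
If a cocycle $b\colon Q\to\ell^2Q$ is weakly inner on each of finitely many subgroups, then it is a limit of cocycles which are inner on each of them.
\end{lem}
\begin{proof}
Apply (U2) to the corresponding elements $v$. The cocycle $g\mapsto b(g)e$ is inner on each subgroup, and it tends to $b$ as $\tau(e)\to1$.
\end{proof}

This section is devoted to the following statement.

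\begin{prop}\label{prop:factors}
Every cocycle $b\colon Q\to\ell^2Q$ is weakly inner on every proper free factor of $F$.
\end{prop}

\subsection{Tight families}

\begin{defn}
A family $(x_g)$ in $\U$ is \emph{tight} if $\sup_g\lambda_r(x_g)\to0$ as $r\to\infty$.
\end{defn}

By (U3), termwise sums and products of tight families are tight. A family of elements of $Q$ is tight, and so is a family of images of finitely many elements of $\U$ under automorphisms of $Q$.

\begin{lem}\label{lem:support}
Let $(x_g)$ be a family in $\U$, let $(\phi_g)$ be a family of automorphisms of $Q$, and let $J\subset\U$. Suppose that $(\phi_g(y)x_g)$ is tight for each $y\in J$, and let $e=\bigvee_{y\in J}s(y)$. Then $(\phi_g(e)x_g)$ is tight.
\end{lem}
\begin{proof}
Given $\epsilon>0$, let $e'$ be a join of finitely many of the $s(y)$ with $\tau(e-e')<\epsilon$. By (U1), we have $e'=\sum_j u_jy_j$ with $u_j\in\U$ and $y_j\in J$, so that $(\phi_g(e')x_g)$ is tight. By (U3),
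\[\lambda_r(\phi_g(e)x_g)\leq\lambda_r(\phi_g(e')x_g)+\epsilon.\]
Since $\epsilon$ was arbitrary, the lemma follows.
\end{proof}

\begin{lem}\label{lem:tight}
Let $A=\langle a_1,\ldots,a_k\rangle<F$, and let $b\colon A\to\U$ be a cocycle such that $(b(g))_{g\in A}$ is tight. Then $b$ is weakly inner on $A$.
\end{lem}
\begin{proof}
Let $\Delta=\sum_i(a_i-1)^*(a_i-1)$. Since $s(\Delta)(a_i-1)^*=(a_i-1)^*$, fact (U1) gives a $v\in\U$ with $\Delta v=\sum_i(a_i-1)^*b(a_i)$. Subtracting $g\mapsto gv-v$ from $b$ preserves tightness, and arranges that
\begin{equation}\label{eq:harm}
\sum_i\big(b(a_i)+b(a_i^{-1})\big)=0.
\end{equation}
We claim that now $b=0$. Otherwise, by (U2) we may multiply $b$ on the right by a projection so that it remains nonzero and takes its values in $\M$. Tightness and~\eqref{eq:harm} are preserved.

Let $w_m$ be the simple random walk on $A$, and set $S_m=b(w_m)$. The increments $S_m-S_{m-1}$ have operator norm at most some constant $C$, and by~\eqref{eq:harm} they have conditional mean zero. Hence $\mathbb{E}\|S_m\|_2^2=\sigma m$ for some $\sigma>0$. Next, expand $\|S_m\|_4^4=\tau((S_m^*S_m)^2)$ in the last increment. The terms of degree one have mean zero, and H\"older's inequality gives
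\[\mathbb{E}\|S_m\|_4^4\leq\mathbb{E}\|S_{m-1}\|_4^4+6C^2\,\mathbb{E}\|S_{m-1}\|_2^2+4C^3\,\mathbb{E}\|S_{m-1}\|_2+C^4.\]
Thus $\mathbb{E}\|S_m\|_4^4\leq C'm^2$ for some $C'$.

Given $\epsilon>0$, choose $r$ with $\lambda_r(b(g))\leq\epsilon$ for all $g\in A$. By the Cauchy--Schwarz inequality, $\|S_m\|_2^2\leq r^2+\epsilon^{1/2}\|S_m\|_4^2$. Therefore
\[\sigma m\leq r^2+(\epsilon C')^{1/2}m\]
for all $m$, which is false for small $\epsilon$.
\end{proof}

\subsection{Transvections}

It suffices to prove Proposition~\ref{prop:factors} for a free factor of rank $n-1$. We fix a decomposition $F=A*\langle c\rangle$ and a basis $a_1,\ldots,a_{n-1}$ of $A$.

For $g\in A$, let $R_g$ be the automorphism which is the identity on $A$ and sends $c$ to $cg$. The map $g\mapsto R_g$ is a homomorphism, so $A_0=\{g\in A\mid R_g\in\Gamma\}$ has finite index in $A$. The group $A_0$ acts on $Q$ through the $R_g$. Let $H<Q$ be the subgroup of elements with finite orbit, and let $\widetilde H<F$ be its preimage. Note that $\widetilde H$ contains both $A$ and $K$.

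For a basis element $x$, let $\partial_x\colon F\to\Z Q$ be the Fox derivative. This is the cocycle which sends $x$ to $1$ and the other basis elements to $0$. For every cocycle $b\colon F\to\U$ and every $g\in A_0$, we have
\begin{equation}\label{eq:chain}
b(R_gw)=\sum_i R_g(\partial_{a_i}w)\,b(a_i)+R_g(\partial_cw)\big(b(c)+c\,b(g)\big).
\end{equation}
Indeed, both sides are cocycles in $w$ for the action twisted by $R_g$, and they agree on the basis.

We define two projections in $\M$ by
\[p=1-\bigvee_{w\in\widetilde H}s(\partial_cw),\qquad f=\bigwedge_{h\in A}(ch)^{-1}p\,(ch).\]
Taking $b=\partial_c$ in~\eqref{eq:chain} gives $\partial_c(R_gw)=R_g(\partial_cw)$. Since $\widetilde H$ is invariant under $R_g$, we see that $R_g(p)=p$ for all $g\in A_0$. Since $R_g(ch)=cgh$, we also have $R_g(f)=f$.

\begin{lem}\label{lem:transv}
For every cocycle $b\colon Q\to\ell^2Q$, the family $((1-f)b(g))_{g\in A}$ is tight.
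\end{lem}
\begin{proof}
Let $w\in\widetilde H$. The left side of~\eqref{eq:chain} takes finitely many values as $g$ ranges over $A_0$. It follows that the family $R_g(\partial_cw)\,c\,b(g)$ is tight. By Lemma~\ref{lem:support} and the invariance of $p$, so is $(1-p)\,c\,b(g)$.

Set $e=1-c^{-1}pc$. We have shown that $e\,b(g)$ is tight for $g\in A_0$. It is then tight for $g\in A$, as one sees by writing $b(gu)=b(g)+gb(u)$ with $u$ in a finite transversal. For fixed $h\in A$, the family
\[h^{-1}eh\,b(g)=h^{-1}\big(e\,b(hg)-e\,b(h)\big)\]
is therefore tight. Since $1-f=\bigvee_{h\in A}h^{-1}eh$, we conclude by applying Lemma~\ref{lem:support} with every $\phi_g$ trivial.
\end{proof}

\subsection{An action on a tree}

In view of Lemmas~\ref{lem:tight} and~\ref{lem:transv}, Proposition~\ref{prop:factors} will follow once we know that $f=0$.

Let $H_0=H\cap cHc^{-1}$. Let $\T$ be the directed graph with vertex set $Q/H$ and edge set $Q/H_0$, in which $qH_0$ runs from $qH$ to $qcH$. It is connected, since $H$ and $c$ generate $Q$.

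\begin{lem}\label{lem:tree}
If $f\neq0$, then $\T$ is a tree and $H_0$ is finite.
\end{lem}
\begin{proof}
We have $p\neq0$. The Fourier coefficients of $p$ are square summable and constant on $A_0$--orbits, so $p$ is supported on $H$. The group $\{x\in Q\mid xf=f\}$ is finite, because $f$ is a nonzero vector of $\ell^2Q$. It is also $A_0$--invariant, and hence it lies in $H$.

The cocycle $\delta(w)=(\partial_cw)\,p$ vanishes on $\widetilde H$, so it descends to a function on $Q/H$. Label each edge by the increment of $\delta$ along it. The edge $qH_0$ has label $qp$, which is nonzero and is supported on its initial vertex $qH\subset Q$. In particular, $\T$ has no loops. Moreover $hp=p$ for $h\in H_0$, so $H_0$ is finite.

Distinct edges with the same initial vertex have distinct labels. Indeed, suppose that $h\in H$ and $hp=p$. Since $f\leq c^{-1}pc$, we get $(c^{-1}hc)f=f$. Thus $c^{-1}hc\in H$, and $h\in H_0$.

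Suppose that $\T$ contains an embedded cycle. The signed sum of its labels is zero. Choose a vertex $qH$ which is initial for some edge of the cycle. The restriction of the sum to $qH$ is, up to sign, either one label or the difference of two distinct labels. Neither is zero, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:factors}]
Suppose that $f\neq0$. The edges $c^kH_0$ form a line $\ell$ in the tree $\T$, along which $c$ translates by one. The stabilizer of $\ell$ is virtually cyclic, since edge stabilizers are finite. As $Q$ is not virtually cyclic, some $a_j$ does not preserve $\ell$. Replacing each $a_i$ which preserves $\ell$ by $a_ia_j$, we may assume that none does.

No intersection $a_i\ell\cap\ell$ contains a ray. Otherwise, suitable elements $c_1=c^{\pm1}$ and $c_2=a_ic^{\pm1}a_i^{-1}$ translate this ray into itself. The elements $c_1^{-k}c_2^k$ with $k\geq0$ all fix its first edge, so two of them coincide. Then $c_1$ and $c_2$ have a common nontrivial power, and $a_i\ell=\ell$.

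Thus $a_i^{\pm1}$ moves the pair of ends of $\ell$ off itself. Choose a neighborhood $V$ of this pair in the space of ends of $\T$ with $a_i^{\pm1}V\cap V=\varnothing$ for all $i$. Let $\theta\in\Aut(F)$ fix $c$ and send $a_i$ to $c^ia_ic^i$. Choose $k>0$ such that $\theta^k\in\Gamma$, and such that $c^j$ maps the complement of $V$ into $V$ whenever $|j|\geq k$. If $1\neq w\in A$, then
\[\theta^k(w)=c^{j_0}a_{i_1}^{\pm1}c^{j_1}\cdots a_{i_m}^{\pm1}c^{j_m},\]
where each exponent of $c$ is a nonzero multiple of $k$. This element maps the nonempty complement of $V$ into $V$, so it does not lie in $K$. Since $\theta^k$ preserves $K$, we conclude that $A\cap K=1$.

Now take a nontrivial element of $K$, and write it in reduced form as $g_0c^{\epsilon_1}g_1\cdots c^{\epsilon_m}g_m$, with $g_j\in A$ and $\epsilon_j=\pm1$. We have $m\geq1$, and the word traces a closed path of length $m$ in $\T$. This path must backtrack. So for some $j$ we have $\epsilon_{j+1}=-\epsilon_j$, and either $g_j$ or $cg_jc^{-1}$ lies in $H_0$. Then $g_j$ is a nontrivial element of $A$ which has finite order in $Q$, contradicting $A\cap K=1$. Hence $f=0$.
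\end{proof}

\subsection{Primitive elements}

\begin{cor}\label{cor:torsion}
Every primitive element of $F$ has finite order in $Q$.
\end{cor}
\begin{proof}
Suppose that $x_1,\ldots,x_n$ is a basis of $F$ in which $x_2$ has infinite order in $Q$, and let $b\colon Q\to\ell^2Q$ be a cocycle. By Proposition~\ref{prop:factors}, it is weakly inner on $\langle x_1,\ldots,x_{n-1}\rangle$ and on $\langle x_2,\ldots,x_n\rangle$, say with elements $v$ and $v'$. As $n\geq3$, we get $(x_2-1)(v-v')=0$. Since $x_2$ fixes no nonzero vector of $\ell^2Q$, we have $s(x_2-1)=1$, and so $v=v'$ by (U1). Thus $b$ is weakly inner on $F$. Lemma~\ref{lem:approx} now gives $L=0$, a contradiction.
\end{proof}

\section{Energy calculations}\label{sec:energy}

In this section, $S$ denotes the Riemann sphere $\PP^1$ with $n+1$ punctures. A \emph{marked cover} $Y\to S$ is the regular cover with deck group $Q$ determined by an isomorphism $\pi_1(S)\to F$.

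A closed annulus $N\subset S$ is \emph{standard} if it has two punctures on one side and $n-1$ on the other. The core of $N$ and the loops about the punctures are primitive, so they have finite order in $Q$ by Corollary~\ref{cor:torsion}. Since $n\geq3$, the fundamental groups of the two sides of $N$ are proper free factors.

\subsection{The energy of a cohomology class}

Let $\Omega$ be the Hilbert space of $Q$--equivariant one--forms on $Y$ with values in $\ell^2Q$ which are square integrable over $S$. We write $\alpha=\alpha^++\alpha^-$ and $\Omega=\Omega^+\oplus\Omega^-$ for the decomposition into types $(1,0)$ and $(0,1)$. The Hermitian form
\[[\alpha,\beta]=i\int_S\langle\alpha\wedge\beta\rangle=\langle\alpha^+,\beta^+\rangle-\langle\alpha^-,\beta^-\rangle\]
does not depend on the conformal structure. Hermitian forms are linear in the first variable.

For a cocycle $b\colon Q\to\ell^2Q$, a \emph{$b$--map} is a smooth map $U\colon Y\to\ell^2Q$ which satisfies $U(qy)=qU(y)+b(q)$ and is locally constant over a neighborhood of each puncture. Let $\W\subset\Omega$ be the closure of the set of all the forms $dU$, and let $\E\subset\W$ be the closure of the set of those with $b=0$.

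\begin{lem}\label{lem:derham}
The following conclusions hold:
\begin{enumerate}
\item For each standard annulus $N$, there is a constant $C$ such that every $b$ has a $b$--map $U$ which is locally constant over a neighborhood of $N$ and satisfies $\|dU\|\leq C\|b\|$.
\item The rule $b\mapsto dU$ induces a topological isomorphism $L\to\W/\E$ which commutes with right translations.
\end{enumerate}
\end{lem}
\begin{proof}
Complete $Y$ to a branched cover $\overline Y\to\PP^1$. The preimage of $N$ and of small closed discs about the punctures is a locally finite union of disjoint compact pieces. Choose a smooth compactly supported function $\eta\geq0$ on $\overline Y$ which is constant near each piece and positive on a closed fundamental domain. Dividing by the sum of its translates, we may assume that $\sum_q\eta(q^{-1}y)=1$. Then $U(y)=\sum_q\eta(q^{-1}y)b(q)$ satisfies (1).

The map $b\mapsto dU+\E$ is therefore well defined and bounded, and its image is dense. It kills coboundaries, since these have constant $b$--maps. It remains to bound it from below on $L$. Fix a relatively compact, connected, smoothly bounded domain in $Y$ which contains a small disc $O$ and its translates $xO$ by the basis elements of $F$. If $v$ is the mean of a $b$--map $U$ on $O$, then its mean on $xO$ is $xv+b(x)$. The Poincar\'e inequality gives $\|b(x)+xv-v\|\leq C\|dU\|$, as required.
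\end{proof}

The quotient inner product on $\W/\E$ thus gives an inner product $E_Y$ on $L$, which we call the \emph{energy}. The number $E_Y([b],[b])$ is the infimum of $\|dU\|^2$ over all $b$--maps.

\begin{lem}\label{lem:neck}
Let $N$ be a standard annulus. A dense set of classes in $L$ is represented by cocycles $b$ with the following property. There is a locally constant function $w$ of constant norm on the preimage of $N$ such that, for every smooth real function $\psi$ on $S$ which is $0$ on one side of $N$ and $1$ on the other, some $b$--map has differential $w\,d\psi$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:factors} and Lemma~\ref{lem:approx}, the cocycles which are inner on the fundamental groups of both sides are dense. For such a cocycle, each of the two groups fixes a point for the affine action $q\cdot v=qv+b(q)$. So there is an equivariant locally constant map over the complement of $N$. If its values at the two ends of a lift of $N$ are $v_0$ and $v_1$, extend it across this lift by $(1-\psi)v_0+\psi v_1$. The norm of $w=v_1-v_0$ is the same on all lifts, by equivariance.
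\end{proof}

\begin{cor}\label{cor:isotropic}
The form $[\cdot,\cdot]$ vanishes on $\W$.
\end{cor}
\begin{proof}
If $U$ is a $b$--map and $U'$ is a $0$--map, then $\langle dU,U'\rangle$ descends to a compactly supported one--form on $S$. By Stokes' theorem, $[\W,\E]=0$. So the form descends to a continuous form on $L$. We have $[\xi,\xi]=0$ for the classes of Lemma~\ref{lem:neck}, since $d\psi\wedge d\psi=0$. Density and polarization complete the proof.
\end{proof}

\subsection{Relative determinants}

Call an inner product on $L$ \emph{admissible} if it induces the topology of $L$ and makes right translations unitary. The bounded equivariant operators on $L$ carry a normal trace $\tr$ with $\tr(1)=d$, which does not depend on the admissible inner product. If $E$ and $E'$ are admissible, we write $E'(\xi,\xi')=E(G\xi,\xi')$ and set
\[D(E,E')=\tr\log G.\]

The Fuglede--Kadison determinant $\det X=\exp\tr\log|X|$ is multiplicative on invertible operators, is monotone on positive ones, and satisfies $\log\det e^X=\operatorname{Re}\tr X$. See~\cite{FuK} and Section 3.2 of~\cite{Luck}. These facts and Jensen's inequality give the following.

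\begin{itemize}
\item[(D1)] $D(E,E'')=D(E,E')+D(E',E'')$.
\item[(D2)] If $C^{-1}E\leq E'\leq CE$, then $|D(E,E')|\leq d\log C$.
\item[(D3)] If $X$ is equivariant, $\|X-1\|_E<1$, and $E'(\xi,\xi)\geq E(X\xi,X\xi)$ for all $\xi$, then $D(E,E')\geq2\operatorname{Re}\tr\log X$.
\item[(D4)] $D(E,E')\leq d\log(\tr(G)/d)$.
\end{itemize}

An automorphism $\phi$ of $Q$ acts on $L$ by $b\mapsto\phi\circ b\circ\phi^{-1}$. Since $\phi$ preserves $\tau$, conjugation by this map preserves $\tr$. Hence $D$ is unchanged when both inner products are transported by $\phi$. If $Y'$ is obtained from $Y$ by letting $q$ act as $\phi^{-1}(q)$, then the map $U\mapsto\phi\circ U$ shows that $E_{Y'}$ is the transport of $E_Y$.

\subsection{A reduction of Theorem~\ref{thm:main} to the maximum principle}

Let $P\subset\PP^1$ consist of $n$ points, let $B=\PP^1\setminus P$, and let $\widetilde B$ be the universal cover of $B$. For $t\in\widetilde B$, let $S_t$ be the complement in $B$ of the image of $t$. These surfaces form a trivial smooth bundle over $\widetilde B$. So a marked cover of one fiber $S_{t_*}$ extends to marked covers $Y_t\to S_t$. We write $E_t$ for their energies, and set
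\[\Phi(t)=D(E_{t_*},E_t).\]
A $C$--quasiconformal map changes energies by a factor of at most $C$, so $\Phi$ is continuous by (D1) and (D2). We will prove two statements about this function.

\begin{prop}\label{prop:sub}
Near each $t_0\in\widetilde B$, there is a harmonic function $u\leq\Phi$ with $u(t_0)=\Phi(t_0)$.
\end{prop}

Let $z$ be a M\"obius coordinate centered at a point of $P$. On a component of the preimage in $\widetilde B$ of a small punctured disc about this point, we use polar coordinates $(r,\theta)$ with $\theta\in\R$.

\begin{prop}\label{prop:cusp}
As $r\to0$, we have $\Phi(r,0)\to-\infty$. Moreover, $\Phi(r,\theta)-\Phi(r,0)\to0$ uniformly for $\theta$ in a bounded set.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}, given Propositions~\ref{prop:sub} and~\ref{prop:cusp}]
The monodromy of the family assigns an outer automorphism of $F$ to each element of $\pi_1(B)$. Let $\Pi<\pi_1(B)$ be the finite index subgroup whose monodromy preserves $K$. For $\gamma\in\Pi$, the cover $Y_{\gamma t}$ is the cover $Y_t$ with its deck action twisted by an automorphism of $Q$ which does not depend on $t$. Hence $D(E_{\gamma t},E_{\gamma t'})=D(E_t,E_{t'})$. By (D1), there is a homomorphism $\chi\colon\Pi\to\R$ such that
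\[\Phi(\gamma t)=\Phi(t)+\chi(\gamma).\]

The surface $B'=\widetilde B/\Pi$ is a compact Riemann surface with a nonempty finite set removed. By the second assertion of Proposition~\ref{prop:cusp}, the homomorphism $\chi$ vanishes on loops about the punctures. So it is the period map of a real harmonic one--form on the compact surface. Subtracting a primitive of this form from $\Phi$, we obtain a continuous function $\Psi\colon B'\to\R$. By Proposition~\ref{prop:cusp}, it tends to $-\infty$ at every puncture.

Thus $\Psi$ attains a maximum. At a point where it does, Proposition~\ref{prop:sub} gives a harmonic minorant which touches $\Psi$. This minorant has a local maximum and is therefore locally constant. The set where $\Psi$ is maximal is consequently open and closed. So $\Psi$ is constant, which is a contradiction.
\end{proof}

\subsection{Harmonic minorants}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
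Choose a M\"obius coordinate $z$ in which $t_0$ is finite, and use it also as a coordinate near $t_0\in\widetilde B$. Let $\kappa$ be a smooth function which equals $1$ near $t_0$ and is supported in a small disc. For $t$ near $t_0$, we identify $S_t$ with $S_{t_0}$ by the diffeomorphism $z\mapsto z+(t-t_0)\kappa(z)$. The spaces $\Omega$, $\W$, $\E$ and the form $[\cdot,\cdot]$ are then independent of $t$. The forms of type $(1,0)$ at $t$ are the multiples of $dz+\mu_t\,d\bar z$, where
\[\mu_t=\frac{(t-t_0)\kappa_{\bar z}}{1+(t-t_0)\kappa_z}.\]
We regard $\mu_t$ as an operator $\Omega^+\to\Omega^-$. It is holomorphic in $t$ and vanishes at $t_0$. We write $\|\cdot\|_t$ for the norms on $\Omega$ and $L$ at $t$. Norms, inner products and types without a subscript refer to $t_0$.

By Corollary~\ref{cor:isotropic}, the two components of any $\alpha\in\W$ have equal norm, for each of these conformal structures. In particular, the projections $\E^\pm$ of $\E$ to $\Omega^\pm$ are closed. There is a partial isometry $T\colon\Omega^-\to\Omega^+$ which sends $\varepsilon^-$ to $\varepsilon^+$ for $\varepsilon\in\E$, and which vanishes on the orthogonal complement of $\E^-$.

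For $\xi\in L$, let $\alpha_\xi\in\W$ be the representative orthogonal to $\E$. Since also $[\alpha_\xi,\E]=0$, the form $\alpha_\xi^+$ is orthogonal to $\E^+$. We set
\[\varphi=2(1-T\mu_t)^{-1}\alpha_\xi^+,\qquad\omega_t(\xi)=\varphi+\mu_t\varphi.\]
The form $\omega_t(\xi)$ has type $(1,0)$ at $t$ and depends holomorphically on $t$. We have an orthogonal decomposition $\varphi=2\alpha_\xi^++T\mu_t\varphi$. For $\varepsilon\in\E$, it follows that
\begin{equation}\label{eq:closed}
[\varepsilon,\omega_t(\xi)]=\langle T\varepsilon^-,T\mu_t\varphi\rangle-\langle\varepsilon^-,\mu_t\varphi\rangle=0.
\end{equation}
It also follows that
\begin{equation}\label{eq:norm}
\|\omega_t(\xi)\|_t^2=[\omega_t(\xi),\omega_t(\xi)]
=4\|\alpha_\xi^+\|^2+\|T\mu_t\varphi\|^2-\|\mu_t\varphi\|^2\leq2\|\xi\|^2.
\end{equation}

Define an equivariant operator $X_t$ on $L$ by
\[E_{t_0}(X_t\zeta,\xi)=[\alpha_\zeta,\omega_t(\xi)].\]
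It is antiholomorphic in $t$. We have $X_{t_0}=1$, since $2\langle\alpha_\zeta^+,\alpha_\xi^+\rangle=\langle\alpha_\zeta,\alpha_\xi\rangle$ by Corollary~\ref{cor:isotropic}.

By~\eqref{eq:closed}, we may replace $\alpha_\zeta$ in this definition by any representative $\alpha\in\W$ of $\zeta$. Only the component of $\alpha$ of type $(1,0)$ at $t$ contributes, and its norm is $\|\alpha\|_t/\sqrt2$. So~\eqref{eq:norm} gives
\[|E_{t_0}(X_t\zeta,\xi)|\leq\|\alpha\|_t\,\|\xi\|.\]
Hence $\|X_t\zeta\|\leq\|\zeta\|_t$. By (D1) and (D3), we get
\[\Phi(t)\geq\Phi(t_0)+2\operatorname{Re}\tr\log X_t\]
near $t_0$. The right side is harmonic, and equals $\Phi(t_0)$ at $t_0$.
\end{proof}

\subsection{Colliding punctures}

\begin{proof}[Proof of Proposition~\ref{prop:cusp}]
Choose $\rho>0$ so that $\{|z|\leq\rho\}$ contains no other point of $P$. For $2r<\rho$, the annulus $N_r=\{2r\leq|z|\leq\rho\}$ is standard in $S_{(r,\theta)}$.

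The surface $S_{(r,0)}$ is carried to $S_{(r,\theta)}$, compatibly with the marked covers, by a diffeomorphism which rotates the inner disc through $\theta$ and fixes the outer disc. We may interpolate the angle across $N_r$ with derivative $O(|\theta|/\log(\rho/2r))$ in the variable $\log|z|$. The dilatation then tends to $1$ as $r\to0$, uniformly for bounded $\theta$. The second assertion follows from (D2).

For the first assertion, fix a small $r_0$ and let $r\leq r_0$. Identify $S_{(r_0,0)}$ with $S_{(r,0)}$ by a radial diffeomorphism which scales the inner disc by $r/r_0$ and fixes the outer disc. Write
\[E_{(r,0)}(\xi,\xi')=E_{(r_0,0)}(G_r\xi,\xi').\]
The identification is conformal off $N_{r_0}$, so it preserves the energy of the maps in Lemma~\ref{lem:derham}(1). The positive operators $G_r$ are therefore uniformly bounded.

Let $\xi$ be one of the classes given by Lemma~\ref{lem:neck} for $N_{r_0}$. We may choose the function $\psi$ on $N_r$ with Dirichlet integral $O(1/\log(\rho/2r))$, while the norm of $w$ does not depend on $r$. Thus $E_{(r,0)}(\xi,\xi)\to0$. These classes are dense, so $G_r\to0$ strongly. Since the trace is normal, we get $\tr G_r\to0$. As $d>0$, it follows from (D1) and (D4) that $\Phi(r,0)\to-\infty$.
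\end{proof}

\end{document}
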